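\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\e{\varepsilon}
\def\UN{{\mathcal U}_N}
\def\SU{{\mathcal{SU}}_N}
\def\GL{{\mathcal{GL}}_N}
\def\slN{{\mathfrak{sl}}_N}
\def\suN{{\mathfrak{su}}_N}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Wg}{Wg}

\begin{document}

\title{Unitary matrix integrals and a maximum principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Collins, Guionnet and Maurel-Segala
that, at small coupling, the free energy of a unitary matrix integral converges
to the sum of its formal expansion. A maximum principle for the heat flow on
the complexified group shows that the integral has no zeros in a disc
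independent of the dimension, and the theorem follows from Cauchy's estimates.
The same proof covers complex couplings and arbitrary polynomial potentials.
\end{abstract}

\maketitle

\section*{Introduction}

Since the work of 't Hooft \cite{Ho} and of Br\'ezin, Itzykson, Parisi and
Zuber \cite{BIPZ}, large matrix integrals have been computed by expanding them
in the coupling constant and letting the dimension grow in each coefficient.
It then has to be proved that the resulting series describes the integral
itself. We consider this problem for
\begin{equation}\label{integral}
I_N(z):=\int_{\UN^m}e^{zN\Tr V(U_i,U_i^*,A_i^N,\,1\le i\le m)}\,dU_1\cdots dU_m .
\end{equation}
Here $\UN$ is the unitary group with its Haar probability measure, $\Tr$ is the
unnormalized trace and $V$ is a nonzero non-commutative polynomial. The $A_i^N$
are deterministic $N\times N$ matrices. We suppose that their operator norms
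are bounded by some $M>0$ and that their joint distribution converges:
\begin{equation}\label{hyp}
\|A_i^N\|\le M,\qquad
\tau_N(P):=\frac1N\Tr P(A_1^N,\dots,A_m^N)\longrightarrow\tau(P)
\end{equation}
for every polynomial $P$. Near $z=0$ we set $F_N:=N^{-2}\log I_N$, with
$F_N(0)=0$.

Collins \cite{Co} showed that each derivative $F_N^{(k)}(0)$ has a limit
$f_k(V,\tau)$. For Hermitian $A_i^N$ and real-valued $\Tr V$, Collins, Guionnet
and Maurel-Segala \cite[Theorem 0.1]{CGM} proved that
$\sum_kf_k(V,\tau)z^k/k!$ converges in a disc depending only on $M$ and $V$,
and that its sum is the limit of $F_N(z)$ at the real points of that disc. They
observed that convergence at complex points would give another proof, and left
it as an open question. We shall see that this is the shorter route.

Write $V=\sum_jc_jq_j$, where the monomial $q_j$ has $d_j$ letters among the
$U_i,U_i^*$ and $e_j$ letters among the $A_i$, and put
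\begin{equation}\label{constants}
D:=\max(1,\max_jd_j),\qquad L:=\sum_j|c_j|\,2^{d_j}M^{e_j},\qquad
\e:=\frac1{80DL}.
\end{equation}

\begin{theorem}\label{main}
Assume \eqref{hyp}. Then the limits $f_k(V,\tau):=\lim_NF_N^{(k)}(0)$ exist and
depend only on $V$ and $\tau$, and the series
$$F_{V,\tau}(z):=\sum_{k\ge1}f_k(V,\tau)\frac{z^k}{k!}$$
converges for $|z|<2\e$. For large $N$, the function $I_N$ has no zeros in the
disc $\{z\in\C:|z|\le\e\}$, and uniformly on this disc
$$\lim_{N\to\infty}\frac1{N^2}\log I_N(z)=F_{V,\tau}(z).$$
\end{theorem}

When $z$ and $\Tr V$ are real, the logarithm is the usual one, and the norm of
a Hermitian matrix is its spectral radius. So Theorem \ref{main} contains
\cite[Theorem 0.1]{CGM}.

The proof in \cite{CGM} has four steps: the limit points of the model solve a
Schwinger-Dyson equation; so does the formal limit, by the cumulant estimates
of \cite{Co}; the equation has at most one solution in each of these two
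senses; and the formal solution converges. Guionnet and Novak \cite{GN} gave a
more conceptual proof of uniqueness and, using concentration of measure and a
hierarchy of such equations, obtained the higher order corrections.
Buc-d'Alch\'e \cite{Bu} interpreted these in terms of maps. For Hermitian
models, Parraud and Schnelli \cite{PS} use instead an interpolation with free
operators.

Our argument needs no Schwinger-Dyson equation, concentration estimate or
enumeration. We run the heat flow from the integrand, which converges to the
integral, and show that no zero can appear along the way. The reason is a
maximum principle, proved by a computation with $2\times2$ blocks. Beyond
elementary complex analysis, we use only the basic properties of the heat
kernel of a compact group and the fact that Haar moments are rational in $N$.

The best known example of \eqref{integral} is the
Harish-Chandra-Itzykson-Zuber integral, where $V=U^*AUB$. For this integral,
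Goulden, Guay-Paquet and Novak \cite{GGN} reduced complex convergence to the
absence of zeros, and our last step is the same classical reduction. Novak
\cite{No} then obtained non-vanishing and a full topological expansion for it
and for the Br\'ezin-Gross-Witten integral, through character expansions and
monotone Hurwitz numbers. We know of no earlier result of this kind for general
$V$.

Several of our tools have antecedents. Propagating gradient bounds along a heat
flow goes back to Bakry and \'Emery \cite{BE}, and the detour through the
special unitary group is familiar from concentration of measure
\cite[Section 4.4]{AGZ}. Lemma \ref{inward} is an analytic counterpart, uniform
in $N$, of the confinement of complex Langevin dynamics \cite{Pa}, which Cai,
Di and Dong \cite{CDD} studied for an $SU(2)$ model at small coupling. Lemma
\ref{coefficients} combines rationality in $N$ with an a priori bound, in the
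spirit of the polynomial method of \cite{CGTV}.

Section \ref{notations} fixes the notation. Section \ref{secmax} proves the
maximum principle on the special unitary group, and section \ref{seczeros}
applies it to \eqref{integral}. Theorem \ref{main} is deduced in section
\ref{secasym}.

\section{Notations}\label{notations}

We write $\GL$ for the group of invertible complex $N\times N$ matrices, $\SU$
for the special unitary group, $\slN$ for the traceless complex matrices and
$\suN$ for the antihermitian ones among them. The matrix units are $E_{jk}$.
The set
$$\Omega:=\{G\in\GL:\ \det G=1,\ \|G\|\le2,\ \|G^{-1}\|\le2\}$$
is compact, contains the identity $I$, and is stable under left and right
multiplication by $\SU$. We put $K:=\SU^m$ and
$\|f\|_\Omega:=\max_{\Omega^m}|f|$. Integrals over compact groups are taken
against the Haar probability measure unless another measure is shown.

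\subsection{Derivatives}
Let $(X_a)$ be an orthonormal basis of $\suN$ for the inner product $-\Tr(XY)$.
For $f$ holomorphic on an open subset of $\GL$ and $Y\in\slN$, set
$$\partial_Yf(G):=\frac{d}{ds}f(Ge^{sY})\Big|_{s=0},\qquad
\nabla f:=\sum_a(\partial_{X_a}f)X_a,\qquad
\Delta f:=\sum_a\partial_{X_a}^2f .$$
The gradient $\nabla f$ takes values in $\slN$. The Laplacian $\Delta$ does not
depend on the basis, so it commutes with left and right translations by $\SU$.
Since $\partial_Yf$ is complex linear in $Y$, we have at each point
\begin{equation}\label{product}
\Delta(uh)=h\Delta u+u\Delta h+2\,\partial_{\nabla u}h .
\end{equation}
If $\partial_Yf(G)=\Tr(YQ)$ for all $Y\in\slN$, then
$\nabla f(G)=N^{-1}(\Tr Q)I-Q$, and so
\begin{equation}\label{gradient}
\|\nabla f(G)\|\le2\|Q\|.
\end{equation}
For functions on $\GL^m$, the operators $\partial_{i,Y}$, $\nabla_i$ and
$\Delta_i$ act on the $i$-th matrix.

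\subsection{Heat flow}
The operator $\sum_i\Delta_i$ restricts to the Laplacian of the compact
connected group $K$. Let $(p_t)_{t\ge0}$ be its heat kernel started at the
identity. These probability measures are invariant under conjugation, depend
weakly continuously on $t$, and converge to the Haar measure as $t\to\infty$.
For $f$ holomorphic on $\GL^m$, define
$$P_tf(G):=\int_Kf(GU)\,p_t(dU).$$
This function is holomorphic in $G\in\GL^m$ and continuous in $(t,G)$. On each
coset $GK$ it is the ordinary heat flow of $f$. Hence
\begin{equation}\label{heat}
\partial_tP_tf=\sum_i\Delta_iP_tf\quad(t>0),\qquad
\lim_{t\to\infty}P_tf(I,\dots,I)=\int_Kf .
\end{equation}
Invariance under conjugation gives $P_tf(GS)=\int_Kf(GUS)\,p_t(dU)$ for
$S\in K$. Differentiating in $S$, we find, entry by entry,
\begin{equation}\label{commute}
\nabla_iP_tf=P_t\nabla_if .
\end{equation}

\section{A maximum principle}\label{secmax}

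We show here that a complex weight $e^W$ acts on holomorphic functions as if it
were a positive measure on $\Omega^m$, provided the gradient of $W$ is not too
large.

\begin{theorem}\label{maxprinciple}
Let $W$ be holomorphic on $\GL^m$, with $\|\nabla_iW\|\le N/10$ on $\Omega^m$
for all $i$. Then for every holomorphic function $f$ on $\GL^m$,
$$\Big|\int_Kfe^W\Big|\le\|f\|_\Omega\,\Big|\int_Ke^W\Big| .$$
In particular, taking $f=e^{-W}$, we have $\int_Ke^W\ne0$.
\end{theorem}

The point is that, on holomorphic functions, $\Delta$ contains a drift of order
$N$ directed into $\Omega$. This drift absorbs any smaller complex one.

\begin{lemma}\label{inward}
Let $h$ be holomorphic in a neighborhood of $\Omega$ in $\GL$, and suppose that
$\re h$ attains its maximum over $\Omega$ at $G$. Then for all $Y\in\slN$ with
$\|Y\|\le N/4$,
$$\re\,(\Delta h+\partial_Yh)(G)\le0 .$$
\end{lemma}

\begin{proof}
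Left and right translations by $\SU$ preserve $\Omega$, commute with $\Delta$,
and replace $Y$ by a unitary conjugate. By the singular value decomposition we
may therefore assume that $G=\diag(g_1,\dots,g_N)$, with $1/2\le g_j\le2$ and
$\prod_jg_j=1$. Let $h'$ and $h''$ be the first and second differentials of $h$
at $G$ with respect to the matrix entries. They are complex linear and complex
bilinear, and
$$\partial_X^2h(G)=h''(GX,GX)+h'(GX^2).$$

We first prove that
\begin{equation}\label{drift}
\re\Delta h(G)\le\re h'(GB),\qquad B:=\diag(b_j),\quad
b_j:=\sum_{k=1}^N\frac{g_k-g_j}{g_k+g_j}.
\end{equation}
Choose the basis of $\suN$ made of $N-1$ diagonal matrices and, for each $j<k$,
the two matrices $X/\sqrt2$ with
\begin{equation}\label{pair}
X=E_{jk}-E_{kj}\qquad\text{or}\qquad X=\sqrt{-1}\,(E_{jk}+E_{kj}).
\end{equation}
A diagonal basis element $X_a$ contributes at most $0$ to $\re\Delta h(G)$,
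because $Ge^{sX_a}\in\Omega$ for real $s$. Now fix $j<k$, and set
$\Pi:=E_{jj}+E_{kk}$ and $H:=h''(E_{jk},E_{kj})$. Both matrices \eqref{pair}
satisfy $X^2=-\Pi$, so the corresponding two basis elements contribute to
$\Delta h(G)$ the amount
\begin{equation}\label{contribution}
-2g_jg_kH-h'(G\Pi).
\end{equation}
For each of the matrices \eqref{pair}, the curve $s\mapsto e^{sX}Ge^{sX}$ lies
in $\Omega$. At $s=0$ its velocity is $(g_j+g_k)X$ and its acceleration is
$-2(g_j+g_k)\Pi$. Adding the second derivatives of $\re h$ along these two
curves gives
$$\re\big[-4(g_j+g_k)^2H-4(g_j+g_k)h'(\Pi)\big]\le0,$$
that is, $-\re H\le\re h'(\Pi)/(g_j+g_k)$. So the real part of
\eqref{contribution} is at most
$$\re h'\Big(\frac{2g_jg_k}{g_j+g_k}\Pi-G\Pi\Big)
=\frac{g_k-g_j}{g_k+g_j}\,\re h'\big(G(E_{jj}-E_{kk})\big).$$
Summing over $j<k$ proves \eqref{drift}.

Next we check that $B+Y$ points into $\Omega$. Suppose $g_j=2$. The numbers
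$x_k:=\frac12\log(2/g_k)$ lie in $[0,\log2]$ and have sum $\frac N2\log2$.
Since $\tanh$ is concave on this interval and $\tanh(\log2)=3/5$,
$$b_j=-\sum_k\tanh x_k\le-\frac35\sum_k\frac{x_k}{\log2}=-\frac{3N}{10}.$$
Replacing each $g_k$ by its inverse shows that $b_j\ge3N/10$ if $g_j=1/2$.
Consider the curve $\gamma(s):=Ge^{sB}e^{sY}$ for $s\ge0$. It has determinant
one because $\Tr B=\Tr Y=0$, and
$$\|\gamma(s)\|\le\max_jg_je^{s(b_j+N/4)},\qquad
\|\gamma(s)^{-1}\|\le\max_jg_j^{-1}e^{s(-b_j+N/4)}.$$
As $1/4<3/10$, both bounds are at most $2$ for small $s\ge0$. For such $s$ we
have $\gamma(s)\in\Omega$, and so $\re h'(GB+GY)\le0$. Together with
\eqref{drift}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maxprinciple}]
Let $u_t:=P_te^W$, and consider the condition
\begin{equation}\label{good}
\|\nabla_iu_t\|<\frac N8\,|u_t|\quad\text{on $\Omega^m$, for all $i$.}
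\end{equation}
It holds at $t=0$, and it implies that $u_t$ has no zeros on $\Omega^m$. We
claim that if \eqref{good} holds for all $t\in[0,T]$, then for these $t$ and
every holomorphic $f$,
\begin{equation}\label{ratio}
|P_t(fe^W)|\le\|f\|_\Omega\,|u_t|\quad\text{on }\Omega^m .
\end{equation}
Indeed, by \eqref{product} and \eqref{heat}, the ratio $h_t:=P_t(fe^W)/u_t$
satisfies $h_0=f$ and
$$\partial_th_t=\sum_i(\Delta_ih_t+\partial_{i,Y_i}h_t),\qquad
Y_i:=\frac{2\nabla_iu_t}{u_t},\qquad\|Y_i\|\le\frac N4 .$$
Let $\delta>0$ and take a maximum point of $\re h_t(G)-\delta t$ on
$[0,T]\times\Omega^m$. If $t>0$ at this point, then
$\re\partial_th_t\ge\delta$ there, whereas Lemma \ref{inward}, applied in each
of the $m$ variables, gives $\re\partial_th_t\le0$. So the maximum is attained
at $t=0$. Letting $\delta\to0$ yields $\re h_t\le\|f\|_\Omega$, and multiplying
$f$ by constants of modulus one gives \eqref{ratio}.

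Suppose now that \eqref{good} fails at some time. By compactness of $\Omega^m$
there is a first such time $T_*>0$. For $t<T_*$, apply \eqref{ratio} to
$f=e^{-W}$ and to $f=x^*(\nabla_iW)y$, where $x,y\in\C^N$ are unit vectors. In
the second case $P_t(fe^W)=x^*(\nabla_iu_t)y$ by \eqref{commute}. We obtain
$$1\le\|e^{-W}\|_\Omega\,|u_t|,\qquad
\|\nabla_iu_t\|\le\frac N{10}\,|u_t|\qquad\text{on }\Omega^m .$$
By continuity these inequalities still hold at $t=T_*$, where they imply
\eqref{good}, a contradiction. Hence \eqref{good} and \eqref{ratio} hold for
all $t$. Evaluate \eqref{ratio} at $(I,\dots,I)$ and let $t\to\infty$.
\end{proof}

\section{Absence of zeros for the matrix model}\label{seczeros}

We return to the integral \eqref{integral}, with the constants
\eqref{constants}. The convergence of $\tau_N$ plays no role in this section.

\begin{theorem}\label{zerofree}
There is $N_0=N_0(D)$ such that, for $N\ge N_0$ and all matrices $A_i^N$ of
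norm at most $M$,
$$I_N(z)\ne0\quad\text{and}\quad|F_N(z)|\le1\qquad\text{for }|z|\le2\e .$$
Consequently $|F_N^{(k)}(0)|\le k!\,(2\e)^{-k}$ for all $k$.
\end{theorem}

\begin{proof}
Let $\T$ be the unit circle. For $\lambda\in\T^m$ and $G\in\GL^m$, put
$$v_\lambda(G):=\Tr V\big(\lambda_iG_i,(\lambda_iG_i)^{-1},A_i^N,\,1\le i\le m\big),
\qquad Z_\lambda(z):=\int_Ke^{zNv_\lambda}.$$
Multiplication $\T\times\SU\to\UN$ is a surjective homomorphism, so it carries
Haar measure to Haar measure. Thus $I_N=\int_{\T^m}Z_\lambda\,d\lambda$.

On $\Omega^m$, the monomial $q_j$ and its cyclic rotations have norm at most
$2^{d_j}M^{e_j}$. By the product rule, $\partial_{i,Y}\Tr q_j=\Tr(YQ)$, where
$Q$ is a signed sum of at most $d_j$ of these rotations. In view of
\eqref{gradient},
$$|v_\lambda|\le NL,\qquad\|\nabla_iv_\lambda\|\le2DL\qquad\text{on }\Omega^m .$$
So Theorem \ref{maxprinciple} applies to $W=zNv_\lambda$ whenever $|z|\le4\e$.
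It shows that $Z_\lambda(z)\ne0$ and, with $f=Nv_\lambda$, that
$|Z_\lambda'(z)/Z_\lambda(z)|\le N^2L$. The logarithm $\phi_\lambda$ of
$Z_\lambda$ with $\phi_\lambda(0)=0$ therefore satisfies
$$|\phi_\lambda(z)|\le4\e LN^2\le N^2/20\qquad\text{for }|z|\le4\e .$$

It remains to see that averaging over $\lambda$ causes no cancellation. The
derivative $Z_\lambda^{(k)}(0)=\int_K(Nv_\lambda)^k$ is a trigonometric
polynomial of degree at most $kD$ in each $\lambda_i$. It is unchanged when
$\lambda_i$ is multiplied by an $N$-th root of unity $\omega$, since
$\omega I\in\SU$. It is therefore independent of $\lambda$ when $kD<N$. Writing
$\mathbf1=(1,\dots,1)$, we see that $\phi_\lambda-\phi_{\mathbf1}$ vanishes at
$0$ to order at least $N/D$. The Schwarz lemma gives
$$|\phi_\lambda(z)-\phi_{\mathbf1}(z)|\le\frac{N^2}{10}\,2^{-N/D}\le\frac14
\qquad\text{for }|z|\le2\e,\ N\ge N_0(D).$$
On this disc we thus have $I_N=e^{\phi_{\mathbf1}}(1+\eta)$, where
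$\eta:=\int_{\T^m}(e^{\phi_\lambda-\phi_{\mathbf1}}-1)\,d\lambda$ satisfies
$\eta(0)=0$ and $|\eta|\le e^{1/4}-1<1/2$. Hence $I_N\neq0$ and
$|F_N|\le1/20+N^{-2}\log2\le1$. The last assertion is Cauchy's estimate.
\end{proof}

\section{Application to the asymptotics of the free energy}\label{secasym}

The only ingredient still missing is the convergence of each Taylor
coefficient. This is the theorem of Collins \cite{Co}, which is taken as known
in \cite{CGM}. We include a proof, since Theorem \ref{zerofree} makes it short.

\begin{lemma}\label{coefficients}
Under \eqref{hyp}, $F_N^{(k)}(0)$ converges for each $k$ to a limit depending
only on $V$ and $\tau$.
\end{lemma}

\begin{proof}
Recall the Weingarten formula \cite{Co,CS}: for $N\ge d$,
$$\int_{\UN}\prod_{l=1}^dU_{i_lj_l}\overline{U_{i'_lj'_l}}\,dU
=\sum_{\sigma,\pi\in S_d}\Wg_N(\sigma,\pi)
\prod_{l=1}^d1_{i_l=i'_{\sigma(l)}}1_{j_l=j'_{\pi(l)}},$$
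where $\Wg_N$ is the inverse of the matrix
$(N^{\#\mathrm{cycles}(\sigma^{-1}\pi)})_{\sigma,\pi\in S_d}$. Monomials with
unequal numbers of entries of $U$ and $\overline U$ have integral zero.

Now $N^2F_N^{(k)}(0)$ is a universal polynomial in the first $k$ Haar moments
of $N\Tr V$. Apply the formula to these moments and sum over the indices. For
$N\ge kD$, this expresses $F_N^{(k)}(0)$ as a fixed polynomial in finitely many
values $\tau_N(w)$ on words $w$, with coefficients that are rational functions
of $N$. Each rational function is a polynomial plus $O(1/N)$. Hence, uniformly
over matrices of norm at most $M$,
\begin{equation}\label{laurent}
F_N^{(k)}(0)=\sum_{r=0}^RN^rQ_r(\tau_N)+O(1/N),
\end{equation}
where $R$ and the polynomials $Q_r$ in the values $\tau_N(w)$ depend only on
$V$ and $k$.

Fix $N$ and let $I_\ell$ be the identity matrix of size $\ell$. The matrices
$A_i^N\otimes I_\ell$, of size $N\ell$, have norm at most $M$ and joint
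distribution $\tau_N$. Applying \eqref{laurent} and Theorem \ref{zerofree} to
them, we see that $\sum_r(N\ell)^rQ_r(\tau_N)$ stays bounded as
$\ell\to\infty$. So $Q_r(\tau_N)=0$ for all $r\ge1$. As $N$ was arbitrary,
\eqref{laurent} reads $F_N^{(k)}(0)=Q_0(\tau_N)+O(1/N)$, and this tends to
$Q_0(\tau)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The limits $f_k(V,\tau)$ exist by Lemma \ref{coefficients}. Theorem
\ref{zerofree} gives the absence of zeros and the bound
$|f_k(V,\tau)|\le k!\,(2\e)^{-k}$, so the series $F_{V,\tau}$ converges for
$|z|<2\e$. For $N\ge N_0$,
$$\sup_{|z|\le\e}|F_N(z)-F_{V,\tau}(z)|
\le\sum_{k\ge1}\frac{\e^k}{k!}\,\big|F_N^{(k)}(0)-f_k(V,\tau)\big| .$$
The $k$-th term is at most $2^{1-k}$ and tends to zero as $N\to\infty$. By
dominated convergence, so does the sum.
\end{proof}

\end{document}
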